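# Free boundary regularity for general elliptic operators of order $2s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimizers of the one-phase (Bernoulli) problem for an arbitrary symmetric Lévy operator whose symbol is comparable to $|\xi|^{2s}$. The Lévy measure may be singular and need not be homogeneous. For every such operator, minimizers are $C^s$ and the free boundary has locally finite $\mathcal H^{d-1}$ measure. Outside a set of dimension at most $d-1-\min\{2s,1\}$, it is locally a Lipschitz graph with arbitrarily small constant. If $s>1/2$, it is $C^{1,\alpha}$ outside a closed $\mathcal H^{d-2}$-null set. For $s\le 1/2$ the linearized energy can be infinite, and we replace linearization by a De Giorgi lemma for the quotient of two minimizers.

## 1. Introduction

Let $d\ge2$ and $s\in(0,1)$. We consider operators
$$Lu(x)=\mathrm{p.v.}\int_{\mathbb R^d}\big(u(x)-u(x+h)\big)K(dh),$$
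where $K$ is a symmetric measure such that, for all $r>0$ and $e\in S^{d-1}$,
$$K(B_{2r}\setminus B_r)\le\Lambda r^{-2s},\qquad \int_{B_r}|h\cdot e|^2K(dh)\ge\lambda r^{2-2s}.\tag{1.1}$$
This class, denoted by $\mathcal G_s(\lambda,\Lambda)$, consists of the symmetric Lévy operators with symbol comparable to $|\xi|^{2s}$. It contains $\sum_i(-\partial_{ii})^s$, as well as operators whose measure $K$ is purely atomic.

The *linear* theory for this class is now available. Interior estimates can be found in [FR]. Optimal $C^s$ boundary regularity was recently proved by Grube and Ros-Oton [GR]. It had been obtained before for homogeneous kernels [RS] and for kernels comparable to $|h|^{-d-2s}$ [RW1].

The exponent $s$ is the natural scaling of a *free boundary* problem, and this is how it was found in [RW1]. The problem is to minimize
$$J(u)=\frac12\iint\big(u(x)-u(x+h)\big)^2K(dh)\,dx+|\{u>0\}|,$$
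which is the nonlocal version of the Alt–Caffarelli functional [AC].

For the fractional Laplacian, the extension to $\mathbb R^{d+1}_+$ and a monotonicity formula give a rather complete theory [CRS, DR, DSS, DS, EKPSS]. For kernels comparable to $|h|^{-d-2s}$, minimizers are $C^s$ and nondegenerate [RW1]; see also [ST]. If the kernel is moreover homogeneous and regular enough on the sphere, Ros-Oton and Weidner [RW2] proved that flat free boundaries are $C^{1,\alpha}$. They also showed that regular points form an open dense set, and that there are no other points when $d=2$. Higher regularity is treated in [BRW].

These results on the free boundary rely on the explicit profile $t_+^s$, on the Harnack inequality, and on the regularity of the kernel. None of these is available under (1.1). This paper is about the following question.

*Are free boundaries regular, outside a small set, for every operator in $\mathcal G_s(\lambda,\Lambda)$?*

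### 1.1. Main results

Minimizers and the norms $\|\cdot\|_{L^\infty_\vartheta}$ are defined in Section 2. We write $\Omega=\{u>0\}$ and $\Gamma=\partial\Omega$. We call $\Gamma$ *$\varepsilon$-flat in $B_r(z)$*, in the direction $\nu\in S^{d-1}$, if
$$\{(x-z)\cdot\nu>\varepsilon r\}\cap B_r(z)\subset\Omega\cap B_r(z)\subset\{(x-z)\cdot\nu>-\varepsilon r\}.$$
A point $z\in\Gamma$ is *regular* if, for each $\varepsilon>0$, this holds for arbitrarily small $r$ and suitable $\nu$. The other points of $\Gamma$ form the *singular set* $\Sigma$.

**Theorem 1.1.** *Let $L\in\mathcal G_s(\lambda,\Lambda)$, and let $u$ be a minimizer in $B_2$ with $\|u\|_{L^\infty_s}\le M$. Then*
$$\|u\|_{C^s(B_1)}+\mathcal H^{d-1}(\Gamma\cap B_1)\le C,\qquad \dim_{\mathcal H}(\Sigma\cap B_1)\le d-1-\min\{2s,1\},$$
*where $C=C(d,s,\lambda,\Lambda,M)$. For every $\theta>0$, each regular point has a neighborhood in which $\Omega$ is, after a rotation, the epigraph of a $\theta$-Lipschitz function.*

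In particular, $\Gamma$ is a Lipschitz hypersurface outside a closed subset of $\Sigma$. At regular points it has a tangent plane, which is continuous on $\Gamma\setminus\Sigma$. The central step is the following estimate.

**Theorem 1.2.** *There are $\varepsilon_0,\kappa,C>0$, depending only on $d,s,\lambda,\Lambda,M$, with the following property. Let $u$ be as in Theorem 1.1, and let $\Gamma$ be $\varepsilon$-flat in $B_1$ in the direction $e_d$, with $\varepsilon\le\varepsilon_0$. Then*
$$\Omega\cap B_{1/4}=\{x_d>g(x')\}\cap B_{1/4},\qquad \|\nabla g\|_{L^\infty}\le C\varepsilon^\kappa.$$

For operators of order greater than one we obtain more.

**Theorem 1.3.** *Let $s>1/2$ and $0<\alpha<2s-1$. In Theorem 1.2 we then have $\|g\|_{C^{1,\alpha}}\le C$, with $\varepsilon_0$ and $C$ depending also on $\alpha$. In Theorem 1.1, the set $\Sigma$ is relatively closed, $\Gamma\setminus\Sigma$ is a $C^{1,\alpha}$ hypersurface, and $\mathcal H^{d-2}(\Sigma\cap B_1)=0$. In particular, there are no singular points if $d=2$.*

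The value $s=1/2$ appears for the following reason. The second variation of $J$ at the half-space solution $b(x_d)\asymp(x_d)_+^s$ is
$$Q(\eta)=\frac12\iint b'(x_d)\,b'(x_d+h_d)\big(\eta(x)-\eta(x+h)\big)^2K(dh)\,dx.\tag{1.2}$$
If $s\le1/2$, then $b'\notin L^2(0,1)$. So $Q$ is infinite on bump functions as soon as $K$ charges $\{h_d=0\}$, as it does for $\sum_i(-\partial_{ii})^s$. In this range we do not know whether flat free boundaries are $C^1$, or whether our bound on $\dim_{\mathcal H}\Sigma$ is sharp.

### 1.2. Strategy of the proofs

#### 1.2.1. Flat free boundaries

The main new tool is Lemma 4.1. If two minimizers satisfy $u\le(1-\sigma)v$ up to an error $c\sigma^N$, then $u\le v$ holds exactly in a smaller ball. Nothing is assumed about either free boundary. The proof is a De Giorgi iteration in which $\sigma$ plays the role of the level. For the Laplacian, a related strong maximum principle is proved in [ESV].

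We then double variables on the free boundary, borrowing the concave modulus of Ishii and Lions [IL]. If the Lipschitz bound fails, there is a small vector $z$ such that $\Omega+z$ touches $\Omega$ from inside, up to a tiny error. Concavity forces $\Omega+2z$ to lie inside $\Omega$ with a much larger margin. Lemma 4.1 shows that these two facts are incompatible. That flatness should imply Lipschitz regularity goes back to Caffarelli [Caf].

#### 1.2.2. The singular set

We compare a minimizer with its localized translations, as in [SV, CSV, DS, RW2]. The energy cost of this deformation is usually estimated by differentiating the kernel. We put the derivatives on $u$ instead, through a one-dimensional identity related to [AB]. The cost then depends on the Sobolev regularity of $u$, which in turn depends on the size of $\Gamma$. We improve the two together.

#### 1.2.3. Hölder continuity of the normal

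For $s>1/2$ we follow the improvement of flatness scheme of [Sa, DeS]. We replace its barriers by an exact calibration built from the half-line solution of [GR]. Calibrations of this type for nonlocal energies are due to Cabré, Erneta and Felipe-Navarro [CEF].

### 1.3. Outline

Section 2 collects linear tools, and Section 3 contains the basic properties of minimizers. Theorems 1.2, 1.1 and 1.3 are proved in Sections 4, 5 and 6, respectively.

## 2. Preliminaries

We write $x=(x',x_d)$, $\langle x\rangle=\max\{1,|x|\}$, $d_\Gamma=\operatorname{dist}(\cdot,\Gamma)$ and $\|u\|_{L^\infty_\vartheta}=\|u/\langle x\rangle^\vartheta\|_{L^\infty(\mathbb R^d)}$. Constants $c,C,N$ may change from line to line. They depend on $d,s,\lambda,\Lambda$ and on the parameters fixed in each statement. We set
$$\mathcal E(u,v)=\frac12\iint\big(u(x)-u(x+h)\big)\big(v(x)-v(x+h)\big)K(dh)\,dx,$$
so that $\mathcal E(u):=\mathcal E(u,u)\asymp[u]_{H^s}^2$.

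**Definition 2.1.** A nonnegative function $u\in H^s_{\rm loc}(D)\cap L^\infty_\vartheta$, with $\vartheta<2s$, is a *minimizer* in the open set $D$ if
$$J(u+\varphi)-J(u):=2\mathcal E(u,\varphi)+\mathcal E(\varphi)+\int\big(\mathbf 1_{\{u+\varphi>0\}}-\mathbf 1_{\{u>0\}}\big)\ge0$$
for all $\varphi\in H^s(\mathbb R^d)$ with compact support in $D$.

The class $\mathcal G_s(\lambda,\Lambda)$ is invariant under rotations and rescalings. It is compact for the weak convergence of $\min\{1,|h|^2\}K$. If $u$ is a minimizer, so is $u_{z,r}=r^{-s}u(z+r\,\cdot)$, for the rescaled operator. From (1.1) we get
$$\int\min\{|h|^2,r^2\}K(dh)\le Cr^{2-2s},\qquad K(\{h\cdot\nu>r\}\cap B_{Cr})\ge cr^{-2s}.\tag{2.1}$$
We will often use the identity
$$\mathcal E(\eta f)=\mathcal E(f,\eta^2f)+\mathcal R(f,\eta),\qquad \mathcal R(f,\eta)=\frac12\iint f(x)f(x+h)\big(\eta(x)-\eta(x+h)\big)^2K(dh)\,dx.\tag{2.2}$$

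Equations are meant in the sense of distributions. We call $w$ harmonic if $Lw=0$, and subharmonic if $Lw\le0$. For functions that are continuous near the set under consideration, the comparison principle follows by mollification. So does the fact that $w_+$ is subharmonic whenever $w$ is subharmonic in $\{w>0\}$. By [FR, Theorem 2.4.3], for $\sigma,\vartheta<2s$,
$$\|w\|_{C^\sigma(B_{1/2})}\le C\big(\|w\|_{L^\infty_\vartheta}+\|Lw\|_{L^\infty(B_1)}\big).\tag{2.3}$$

**Lemma 2.2.** *There is $c_0>0$ with the following property. Let $w\ge0$ in $\mathbb R^d$ be continuous in $B_{4r}$, with $w\ge m$ in $B_r$ and $Lw\ge-c_0mr^{-2s}$ in $B_{4r}$. Then $w\ge c_0m$ in $B_{2r}$.*

*Proof.* Let $r=1$ and $G=e^{-k|x|^2}$. By (1.1) and (2.1),
$$-\frac{LG(x)}{G(x)}=\int\big(e^{-k|h|^2}\cosh(2kx\cdot h)-1\big)K(dh)\ge ck^{1+s}|x|^2-Ck^s.$$
Fix $k$ large, and compare $w$ with $m(G-e^{-9k})$ in $B_3\setminus\overline B_1$. ∎

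Chains of balls now give the strong maximum principle. They also give the following decay estimate, by the usual iteration [Sil].

**Lemma 2.3.** *Let $0\le f\le1$ be continuous in $B_R$, with $Lf\le R^{-2s}$ there. Assume that, for each $r\in[r_*,R]$, $f$ vanishes in a ball of radius $r/10$ contained in $B_r$. Then $\sup_{B_r}f\le C(r/R)^\beta$ for $r\in[r_*,R]$, with a constant $\beta\in(0,s)$.*

*Proof.* Let $r_j=8^{-j}\tau R$, and assume $f\le8^{-i\beta}$ in $B_{r_i}$ for $i\le j$. Then $w=(8^{-j\beta}-f)_+$ satisfies $Lw\ge-o(1)8^{-j\beta}r_j^{-2s}$ in $B_{r_j/2}$, where $o(1)\to0$ as $\beta,\tau\to0$. If $r_{j+1}\ge r_*$, a bounded number of applications of Lemma 2.2 gives $w\ge c8^{-j\beta}$ in $B_{r_{j+1}}$. This closes the induction when $\beta$ and $\tau$ are small. ∎

We denote by $P_t=e^{-tL}$ the semigroup of $L$.

**Lemma 2.4.** *(a) Let $\mu\ge0$ have compact support and satisfy $\mu(B_r(x))\le r^{d-s}$ for all $x$ and $r$. Then $w=\int_0^1P_t\mu\,dt$ satisfies $\|w\|_{C^s(\mathbb R^d)}+\|Lw-\mu\|_{L^\infty}\le C$.*

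*(b) Let $w$ be bounded, and continuous in $B_{2r}(x)$. Assume $Lw(y)\le F(y_d)$ in this ball, with $F\ge0$. Then, for $t>0$,*
$$w(x)\le Ct^{-d/2s}\int_{B_r(x)}w_++Ctr^{-2s}\sup w_++\Theta(t).$$
*Here $\Theta(t)=t\|F\|_{L^\infty}$. If $s>1/2$, we may instead take $\Theta(t)=Ct^{1-1/2s}\|F\|_{L^1(\mathbb R)}$. If $|Lw(y)|\le F(y_d)$, then*
$$|w(x)-P_tw(x)|\le Ctr^{-2s}\|w\|_{L^\infty}+\Theta(t),\qquad|\nabla P_tw|\le Ct^{-1/2s}\|w\|_{L^\infty}.$$

*Proof.* Let $\rho=t^{1/2s}$. Removing the jumps longer than $\rho$ changes the symbol by at most $C/t$. It also makes the symbol smooth, with derivatives of polynomial growth. So the kernel of $P_t$ is the convolution of a probability measure with $\rho^{-d}q(\cdot/\rho)$, where $q$ lies in a bounded set of Schwartz functions. This gives the bound on $\nabla P_tw$, and also $|P_t\mu|+\rho|\nabla P_t\mu|\le Ct^{-1/2}$. Integrating in $t$ proves (a), since $Lw=\mu-P_1\mu$.

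For (b) we may mollify. Let $X$ be the Lévy process started at $x$, and let $\tau$ be its exit time from $B_r(x)$. Dynkin's formula gives
$$w(x)\le\mathbb E\,w(X_{t\wedge\tau})+\int_0^t\mathbb E\,F(X_{t'}\cdot e_d)\,dt'.$$
The last term is at most $\Theta(t)$, because the density of $X_{t'}\cdot e_d$ is bounded by $C(t')^{-1/2s}$. Dynkin's formula for a bump function gives $\mathbb P(\tau\le t)\le Ctr^{-2s}$. Both claims follow. ∎

## 3. Optimal regularity and nondegeneracy

In this section we prove the basic estimates, without using a Harnack inequality. Testing Definition 2.1 with $\pm t\varphi$ gives
$$0\le-\mathcal E(u,\varphi)\le\big(\mathcal E(\varphi)\,|\{\varphi>0=u\}|\big)^{1/2}\qquad\text{for }\varphi\ge0.\tag{3.1}$$
Hence $\mu=-Lu$ is a nonnegative measure. Taking for $\varphi$ a bump function, we find
$$\mu(B_r(x))\le Cr^{d-s}\qquad\text{whenever }B_{2r}(x)\subset D.\tag{3.2}$$
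Testing with $t\eta u$ shows that $\mathcal E(u,\eta u)=0$ for every cutoff function $\eta$.

**Proposition 3.1.** *Let $u$ be a minimizer in $B_2$ with $\|u\|_{L^\infty_\vartheta}\le M$. Let $x\in B_{3/2}$ and $r\le1/4$.*

*(a) We have $\|u\|_{C^s(B_{7/4})}\le C$, and $u$ is harmonic in $\Omega\cap B_2$.*

*(b) If $x\in\overline\Omega$, then $\sup_{B_r(x)}u\ge cr^s$. If $B_r(x)\subset\Omega$, then $u(x)\ge cr^s$.*

*(c) There is a constant $\beta>0$ such that $|\{d_\Gamma<t\}\cap B_1|\le Ct^\beta$ for all $t>0$.*

*Proof.* (a) Let $w$ be given by Lemma 2.4(a) for the restriction of $\mu$ to $B_{15/8}$. Then $L(u+w)$ is bounded in that ball, and (2.3) applies to $u+w$. The equation in $\Omega$ follows from (3.1).

(b) We may assume $\vartheta>s$.

*Claim.* If $v$ is a minimizer in $B_2$ and $\sup_{B_{2^j}}v\le\delta2^{j\vartheta}$ for all $j\ge0$, with $\delta$ small, then $v(0)=0$.

Take $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$. The competitor $(1-\eta)v$ and (2.2) give
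$$|\{v>0\}\cap B_1|\le\mathcal E(\eta v)=\mathcal R(v,\eta)\le C\delta^2.$$
Lemma 2.4(b), applied to $v\mathbf 1_{B_2}$, gives $\sup_{B_{1/2}}v\le C\delta(t^{-d/2s}\delta^2+t)$. This is at most $2^{-\vartheta}\delta$ if first $t$ and then $\delta$ are small. So $v_{0,1/2}$ satisfies the assumption with $2^{s-\vartheta}\delta$ in place of $\delta$. Iterating proves the claim.

Now suppose that $x\in\Omega$ and $u\le cr^s$ in $B_r(x)$. By (a), $u_{x,\theta r}(y)\le c\theta^{-s}+C\theta^{\vartheta-s}|y|^\vartheta$. For $\theta$ and then $c$ small, the claim gives $u(x)=0$, a contradiction. The first assertion follows, and it extends to $\overline\Omega$ by continuity. Together with (a), it yields a ball of radius $cr$ in $B_{r/4}(x)$ where $u\ge cr^s$. Lemma 2.2 then gives the second assertion.

(c) The balls just found show that $\Gamma$ is porous, and this implies (c). ∎

**Lemma 3.2.** *Let $u_k$ be minimizers in $B_{R_k}$ for $L_k\in\mathcal G_s(\lambda,\Lambda)$, with $R_k\to\infty$, $0\in\Gamma_k$ and $u_k\le M|x|^s$. Along a subsequence, $L_k\to L$ and $u_k\to u$ locally uniformly. The limit is a minimizer in $\mathbb R^d$, with $0\in\Gamma$ and $[u]_{C^s(\mathbb R^d)}\le C$. On each compact set disjoint from $\overline\Omega$, we have $u_k=0$ for large $k$.*

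*Proof.* Everything except minimality follows from rescaled versions of Proposition 3.1. The limit inherits porosity, so $|\Gamma|=0$ and $\mathbf 1_{\Omega_k}\to\mathbf 1_\Omega$ in $L^1_{\rm loc}$. For $\sigma$ slightly larger than $s$, (2.3) gives locally
$$|u_k(x+z)-u_k(x)|\le C|z|^\sigma d_{\Gamma_k}(x)^{s-\sigma}.$$
By Proposition 3.1(c), $(u_k)$ is bounded in $H^{\sigma'}_{\rm loc}$ for some $\sigma'>s$. Hence it converges in $H^s_{\rm loc}$.

Given $\varphi$, choose a cutoff $\eta$ equal to $1$ on its support. Test the minimality of $u_k$ with $\varphi+\eta(u-u_k)$, and let $k\to\infty$. ∎

## 4. Flat free boundaries via doubling of variables

This section contains the proof of Theorem 1.2. We start with the De Giorgi lemma for the quotient of two minimizers. It holds near regular and singular points alike.

**Lemma 4.1.** *Let $u$ and $v$ be minimizers in $B_4$ for the same operator, with $\|u\|_{L^\infty_s}\le M$. There are constants $c,N>0$ such that, for $\sigma\in(0,1/2)$,*
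$$\int_{B_2}\big(u-(1-\sigma)v\big)_+\le c\sigma^N\quad\Longrightarrow\quad u\le v\ \text{ in }B_1.$$

*Proof.* Fix $\tau\in[\sigma/2,\sigma]$ and $1\le r<r+2\delta\le2$. Put
$$w=(1-\tau)v,\qquad f=(u-w)_+,\qquad D=\{u>0=v\},\qquad Z=\int_{B_{r+2\delta}}f.$$
The function $w$ minimizes the functional whose volume term is multiplied by $(1-\tau)^2\le1-\sigma/2$. Since $f\le M\langle x\rangle^s$, every cutoff $\eta\geq0$ supported in $B_{r+2\delta}$ satisfies
$$\mathcal R(f,\eta)\le C\|\nabla\eta\|_\infty^2Z,\qquad\mathcal E(u-w,\eta f)\ge\mathcal E(f,\eta f).\tag{4.1}$$
The second inequality holds because $(u-w)_-$ and $\eta f$ are nonnegative and their product vanishes.

*Step 1.* We estimate the measure of $D$. Let $\rho<\rho'<r+2\delta$, and let $\eta=\sin^2\xi$. Here $\xi$ equals $\pi/2$ in $B_\rho$, vanishes outside $B_{\rho'}$, and is affine in $|x|$ in between.

We test $u$ with $-\eta f$ and $w$ with $\eta f$. The first positivity set loses $D\cap B_\rho$, and the second gains at most $D\cap B_{\rho'}$. Adding the two inequalities, we obtain
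$$|D\cap B_\rho|-(1-\sigma/2)|D\cap B_{\rho'}|\le2\mathcal E(\eta f)-2\mathcal E(u-w,\eta f)\le-2\mathcal E\big((1-\eta)f,\eta f\big).$$
Let subscripts denote values at two points. By the inequality between the arithmetic and geometric means,
$$-\big((1-\eta_1)f_1-(1-\eta_2)f_2\big)(\eta_1f_1-\eta_2f_2)\le f_1f_2\sin^2(\xi_1-\xi_2).$$
So the right-hand side above is at most $2\mathcal R(f,\xi)\le C(\rho'-\rho)^{-2}Z$. We iterate with $\rho_0=r+\delta$ and $\rho_{i+1}=\rho_i+\delta/(2(i+1)^2)$. This gives
$$|D\cap B_{r+\delta}|\le C\delta^{-2}Z\sum_{i\ge0}(1-\sigma/2)^i(i+1)^4\le C\sigma^{-5}\delta^{-2}Z=:Y.$$

*Step 2.* We estimate the energy of $f$. Let $\eta$ now be a standard cutoff between $B_r$ and $B_{r+\delta}$. By (2.2), (4.1) and (3.1),
$$\mathcal E(\eta f)\le-\mathcal E(w,\eta^2f)+CY\le\big(\mathcal E(\eta^2f)\,Y\big)^{1/2}+CY.$$
Also $\mathcal E(\eta^2f)\le2\mathcal E(\eta f)+C\delta^{-2}Z$. Therefore $\mathcal E(\eta f)\le CY$.

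*Step 3.* Replacing $\tau$ by $\tau-\sigma\delta$ replaces $f$ by $\tilde f=(f-\sigma\delta v)_+$. Put $\varphi=\eta f/(\sigma\delta)$. Inside $B_r$ we have
$$\{\tilde f>0\}\subset D\cup\{0<v<\varphi\}.$$
Testing $v$ with $-\varphi$ and using (3.1), we get
$$|\{0<v<\varphi\}|\le\mathcal E(\varphi)+2\big(\mathcal E(\varphi)Y\big)^{1/2}\le C(\sigma\delta)^{-2}Y.$$
The inequalities of Hölder and Sobolev now give
$$\int_{B_r}\tilde f\le C\mathcal E(\eta f)^{1/2}\,|\{\tilde f>0\}\cap B_r|^{1/2+s/d}\le C(\sigma\delta)^{-10}Z^{1+s/d}.$$
We iterate this with $\delta=2^{-i-2}$, $i\ge0$, starting from $\tau=\sigma$ and the ball $B_2$. If the first integral is at most $c\sigma^N$, the integrals tend to zero. Thus $u\le(1-\sigma/2)v$ in $B_1$. ∎

*Proof of Theorem 1.2.* Let $\theta>0$ be small, and assume $\varepsilon\le c\theta^N$ with $N$ large. We show that $\Omega$ is a $2\theta$-Lipschitz epigraph in $B_{1/4}$. For a small constant $\gamma\le1/8$, to be fixed in Step 4, put
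$$\varpi(r)=\theta(2r-r^{1+\gamma}),\qquad\zeta(x)=(|x|-1/2)_+^2,$$
and define
$$a=\max\big\{y_d-x_d-\varpi(|y'-x'|)-\zeta(x):\ x\in\overline\Omega\cap\overline B_{3/4},\ y\notin\Omega,\ |y-x|\le1/5\big\}.$$
If $a\le0$, we have the required cone condition. So assume that $a>0$, and let the maximum be attained at $(x_0,y_0)$.

*Step 1.* We translate this into inclusions. Put $z=y_0-x_0$ and $\ell=|z|>0$. Flatness gives $z_d\le2\varepsilon$. Hence $\ell\le4\varepsilon/\theta$ and $\zeta(x_0)\le\ell$. Moving $x_0$ down increases the maximized expression, so $x_0\in\Gamma$. Moreover,
$$|\zeta(x)-\zeta(x_0)|\le C\ell^{5/4}\qquad\text{for }|x-x_0|\le3\ell^{3/4}.$$
Since $z_d=\varpi(|z'|)+\zeta(x_0)+a$, we have $\ell\le3|z'|+\zeta(x_0)+a$. Therefore
$$2z_d-\varpi(2|z'|)-\zeta(x_0)-a=\theta(2^{1+\gamma}-2)|z'|^{1+\gamma}+\zeta(x_0)+a\ge2c_\gamma\theta\ell^{1+\gamma}.$$

From now on, $u$ and $\Omega$ stand for $u_{x_0,\ell}$ and its positivity set. Put
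$$e=z/\ell,\qquad R=\ell^{-1/4},\qquad m=c_\gamma\theta\ell^\gamma.$$
Then $0\in\Gamma$, $u(e)=0$, $u\le C|x|^s$, and $[u]_{C^s(B_{1/\ell})}\le C$. Note that $m$ is much larger than $1/R$. By the maximality of $a$, with $t=C/R$,
$$(\Omega\cap B_{3R})+e+te_d\subset\Omega,\qquad(\Omega\cap B_{3R})+2e-me_d\subset\Omega.\tag{4.2}$$
For the same reason, inside $B_{3R}$ we have
$$\{x_d>1+2\theta|x'|\}\subset\Omega\subset\{x_d>-2-2\theta|x'|\}.\tag{4.3}$$

*Step 2.* We pass from sets to functions. Let $y$ be either of the two translation vectors in (4.2), and put $f=(u-u(\cdot+y))_+$. This function is subharmonic in $B_{3R}$ and vanishes outside $\Omega$. It is bounded by $C$ in $B_{1/(2\ell)}$, and by $C|x|^s$ elsewhere.

By (4.3), Lemma 2.3 applies to $cf\mathbf 1_{B_{2R}}$ with $r_*=10$. With $\delta=R^{-\beta}$, we obtain
$$u(x)\le u(x+y)+C\delta\langle x\rangle^{3s/2}\qquad\text{for all }x\in\mathbb R^d.\tag{4.4}$$
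Fix a large constant $R_0$, and let $\theta\le1/(2R_0)$. Then $\{x_d>2\}\cap B_{R_0}\subset\Omega$. Define
$$w=\big(u(\cdot+e+te_d)-u+C\delta\big)_+,$$
with $C$ so large that the bracket is positive in $B_{R_0}$. By (4.2) and (4.4),
$$Lw\ge-C\delta\qquad\text{in }\Omega\cap B_{R_0/2}.$$

*Step 3.* We bound $w$ from below. In this step we assume $\delta\le cm^{N_1}$, where $N_1\ge1$ is the constant found below.

By (4.3) and Proposition 3.1(b), there is a constant $T$ such that $u\ge u(10e_d)+1$ on $[T,T+1]e_d$. Dividing a vertical segment into steps of length $m$, we find $p\in[10,T+1]e_d$ with $u(p+me_d)-u(p)\ge cm$. By (4.4),
$$u(p+2e)-u(p)\ge cm-C\delta.$$
Since $t^s\le C\delta$, we have $w\ge cm$ at $p$ or at $p+e$. The same bound, with a smaller $c$, then holds in a ball of radius $cm^{1/s}$.

By (2.1), there is a constant $R_1$ such that $G=\{x_d\ge5\}\cap B_{R_1}$ satisfies $K(G-x)\ge c$ for all $x\in B_4$. We take $R_0=4(R_1+T)$. Applying Lemma 2.2 at most $C\log(2/m)$ times gives
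$$w\ge cm^{N_1}\qquad\text{in }G,$$
where $N_1$ does not depend on $\gamma$.

Let $\eta\in C_c^\infty(B_4)$ equal $1$ in $B_3$. Since $u\in C^s$ and $1+s>2s$, the product rule gives $L(\eta u)\le C$ in $\Omega\cap B_4$. So $\Phi=\eta u+C\mathbf 1_G$ satisfies $L\Phi\le-1$ there. The comparison principle yields $w\ge\sigma\Phi$, with $\sigma=cm^{N_1}$. In particular,
$$(1+\sigma)u\le u(\cdot+e)+C\delta\qquad\text{in }B_3.$$

*Step 4.* Pick $y\in\Omega$ with $|y|^s\le\delta$. Then
$$u(\cdot+y)\le(1-\sigma/2)\,u(\cdot+e)+C\delta\qquad\text{in }B_2.$$
Let $N_2\ge1$ be the exponent of Lemma 4.1, and choose $\gamma=\beta/(8N_1N_2)$. Recall that $\delta=\ell^{\beta/4}$, $m=c\theta\ell^\gamma$ and $\ell\le4\varepsilon/\theta$. So both conditions $\delta\le cm^{N_1}$ and $\delta\le c\sigma^{N_2}$ follow from $\varepsilon\le c\theta^N$.

Lemma 4.1 now gives $u(y)\le u(e)=0$. This contradicts $y\in\Omega$. ∎

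## 5. The singular set

Here we count the balls in which $\Gamma$ is not flat. We first work in the class $\mathcal M$ of minimizers in $\mathbb R^d$, for any $L\in\mathcal G_s(\lambda,\Lambda)$, with $0\in\Gamma$ and $[u]_{C^s(\mathbb R^d)}\le M$. This class is compact. It is invariant under $u\mapsto u_{z,r}$ for $z\in\Gamma$.

Consider the property
$$|\{d_\Gamma<t\}\cap B_1(y)|\le Ct^\beta\qquad\text{for all }u\in\mathcal M,\ y\in\mathbb R^d,\ t>0.\tag{5.1}$$
By Proposition 3.1, it holds for some $\beta\in(0,1)$.

**Lemma 5.1.** *Assume (5.1), and let $s<\sigma<s+\beta/2$ with $\sigma\le1$. Then every $u\in\mathcal M$ satisfies $\|u-u(y)\|_{H^\sigma(B_1(y))}\le C$ for all $y$.*

*Fix $\eta\in C_c^\infty(B_4)$ with $\eta=1$ in $B_3$. For small $z$, put $\Psi_\pm(x)=x\pm\eta(x)z$ and $w_z=(u\circ\Psi_-^{-1}-u)_+$. Then*
$$\Big(\int w_zL\psi\Big)^2\le C|z|^{2\sigma}\mathcal E(\psi)\qquad\text{for all }\psi\in C_c^\infty(\Omega).\tag{5.2}$$

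*Proof. Step 1.* We use difference quotients, as in [Sav]. Let $w=u(\cdot+z)-u$, and let $\xi$ be a cutoff at unit scale. On the supports of $\mu$ and of its translate, $w$ vanishes unless $d_\Gamma\le|z|$. Everywhere, $|w|\le M|z|^s$. So (3.2) and (5.1) give $\mathcal E(w,\xi^2w)\le C|z|^\beta$. By (2.2),
$$\|\xi w\|_{H^s}^2\le C|z|^\beta+C\sup_y\|w\|^2_{L^2(B_1(y))}.$$
Thus a uniform local $H^\tau$ bound, with $\tau\le1$, implies a uniform local $H^{\tau'}$ bound for all $\tau'<s+\min\{\beta/2,\tau\}$. Starting from $|w|\le M|z|^s$, we reach $H^\sigma$ in finitely many steps.

*Step 2.* Choose coordinates so that $z=te_d$ with $t>0$. Put $f^\pm=f\circ\Psi_\pm^{-1}$, $\delta_hf=f(\cdot+h)-f$, and
$$D_h(f)=\frac12\int\big[(\delta_hf^+)^2+(\delta_hf^-)^2-2(\delta_hf)^2\big].$$
The Jacobians of $\Psi_+$ and $\Psi_-$ add up to $2$. So the integrals of $(f^\pm)^2$ and $f^2$ cancel in $D_h(f)$. For $f\in C_c^\infty$, two integrations by parts give
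$$\int f(x)f(x+h)\,dx=-\frac12\iiint|q-p-h_d|\,\partial_df(x',p)\,\partial_df(x'+h',q)\,dp\,dq\,dx'.$$
On each vertical line, $\partial_df^\pm\,dp$ is the push-forward of $\partial_df\,dp$ under $\Psi_\pm$. Using $|a+c|+|a-c|-2|a|=2(|c|-|a|)_+$, we find
$$D_h(f)=\iint\big(t|\eta(x)-\eta(y)|-|a|\big)_+\partial_df(x)\,\partial_df(y)\,da\,dx,\qquad y=x+h+ae_d.$$
Put $t_h=t\min\{|h|,1\}$. The bracket is at most $Ct_h$, and it vanishes unless $|a|\le Ct_h$. Hence $|D_h(f)|\le Ct_h^2\|f\|_{H^1}^2$. Trivially, $|D_h(f)|\le C\|f\|_{L^2}^2$. Polarization and interpolation give
$$|D_h(f)|\le Ct_h^{2\sigma}\|f\|_{H^\sigma}^2.$$

The quantity $D_h(u)$ involves only the values of $u$ in $B_4$ and $B_4(\pm h)$. It does not change if a constant is subtracted from $u$. If $|h|>20$, a different constant may be subtracted in each of the three balls, because $\int(u^++u^--2u)=0$. By Step 1, $|D_h(u)|\le Ct_h^{2\sigma}$. The volume terms cancel too, and $\sigma>s$. Therefore
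$$J(u^+)+J(u^-)-2J(u)=\int D_h(u)K(dh)\le Ct^{2\sigma}.$$

*Step 3.* Both $u^+$ and $u\wedge u^-$ are competitors for $u$. Also $J(u\vee u^-)+J(u\wedge u^-)\le J(u)+J(u^-)$. Hence $J(u+w_z)-J(u)\le Ct^{2\sigma}$. Adding $a\psi$ does not enlarge the positivity set, and $\mathcal E(u,\psi)=0$. So
$$0\le Ct^{2\sigma}+2a\,\mathcal E(w_z,\psi)+a^2\mathcal E(\psi)\qquad\text{for all }a\in\mathbb R,$$
which is (5.2). ∎

We will use two families of functions:
$$\text{(A)}\quad f_z=(u(\cdot+z)-u)_+,\qquad\qquad\text{(B)}\quad f_z=(z\cdot\nabla u)_+.$$
Family (B) is used only when $s>1/2$ and Lemma 5.1 holds with $\sigma=1$. In that case $\nabla u$ is uniformly locally in $L^2$, and it is Hölder continuous inside $\Omega$ by (2.3).

Fix a nonzero function $0\le\psi_0\in C_c^\infty(B_1)$ and a dense sequence $(z_i)$ in $\mathbb R^d$. We call $\psi_0((\cdot-y)/r)$ an *$n$-bump* if $r\ge1/n$ and $B_{2r}(y)\subset\Omega\cap B_n$.

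**Lemma 5.2.** *For either family and each $\varepsilon>0$, there is $n\in\mathbb N$ with the following property. If $u\in\mathcal M$ and $\Gamma$ is not $\varepsilon$-flat in $B_1$, then $|\int f_{z_i}L\psi|\ge1/n$ for some $i\le n$ and some $n$-bump $\psi$.*

*Proof.* Otherwise Lemma 3.2 gives a limit $u\in\mathcal M$ such that $\Omega$ is not a half-space and every $f_z$ is harmonic in $\Omega$. The contribution of $\{|x|>\rho\}$ to the integrals is $O(\rho^{-2s})$, uniformly along the sequence.

Let $\Omega_1$ be a component of $\Omega$. By the strong maximum principle, each $f_z$ is either positive or zero throughout $\Omega_1$. So each directional derivative $\partial_eu$ has a sign in $\Omega_1$, as a distribution. The closed convex cone $\{e:\partial_eu\ge0\text{ in }\Omega_1\}$ and its opposite therefore cover $\mathbb R^d$. Hence this cone contains a half-space $\{e\cdot\nu\ge0\}$.

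Rays in these directions cannot leave $\Omega_1$, since $u$ does not decrease along them. Thus $\Omega_1$ is a half-space with inner normal $\nu$, and $f_\nu>0$ in $\Omega_1$.

Any other component is a half-space with inner normal $-\nu$, and $f_\nu$ vanishes in it. There $Lf_\nu=-\int f_\nu(\cdot+h)K(dh)<0$ by (2.1), which is impossible. So $\Omega=\Omega_1$, a contradiction. ∎

**Proposition 5.3.** *Every $u\in\mathcal M$ satisfies $\dim_{\mathcal H}\Sigma\le d-1-\min\{2s,1\}$. If $s>1/2$, then $\mathcal H^{d-2}(\Sigma)=0$.*

*Proof.* Let $\mathcal N(\ell)$ be the largest cardinality of an $\ell$-separated subset of $\Gamma\cap B_1$. Define $\mathcal N_\varepsilon(\ell)$ in the same way, using only points $x$ for which $\Gamma$ is not $\varepsilon$-flat in $B_\ell(x)$. In Steps 1 and 3, constants depend on $\varepsilon$.

*Step 1.* We claim that, for $\sigma$ as in Lemma 5.1,
$$\mathcal N_\varepsilon(\ell)\le C\ell^{2\sigma-d}.\tag{5.3}$$
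Apply Lemma 5.2, with family (A), to the rescalings $u_{x,\ell}$ at these points. We keep $k\ge c\,\mathcal N_\varepsilon(\ell)$ of the points that are $2n\ell$-separated, and for which the vector $z_i$ and the sign of the integral are the same.

Let $\psi$ be the sum of the corresponding rescaled bumps. They are nonnegative and have disjoint supports, so $\mathcal E(\psi)\le Ck\ell^{d-2s}$. Moreover, $w_{\ell z_i}=f_{\ell z_i}$ in $B_2$, and both functions are bounded by $C\ell^s$. Hence
$$\Big|\int w_{\ell z_i}L\psi\Big|\ge k\,(c\ell^{d-s}-C\ell^{d+s}).$$
Now (5.3) follows from (5.2).

*Step 2.* In an $\varepsilon$-flat ball, $\Gamma$ lies in a thin strip. So
$$\mathcal N(\varepsilon\ell)\le C_d\,\varepsilon^{1-d}\mathcal N(\ell)+C_\varepsilon\ell^{2\sigma-d}.$$
Given $\beta'<\min\{1,2\sigma\}$, we choose $\varepsilon$ small and iterate. This gives $\mathcal N(\ell)\le C\ell^{\beta'-d}$.

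Thus (5.1) for $\beta$ implies (5.1) for every $\beta'<\min\{1,\beta+2s\}$. So (5.1) holds for all $\beta<1$, and (5.3) holds for all $\sigma\in(s,s+1/2)$ with $\sigma\le1$. At a singular point, $\varepsilon$-flatness fails at all small scales for some $\varepsilon$. The dimension bound follows.

*Step 3.* Let $s>1/2$, so that $\sigma=1$ is allowed. Replace $z$ by $tz$ in (5.2), divide by $t^2$, and let $t\to0$. We get
$$\Big(\int(\eta\,z\cdot\nabla u)_+L\psi\Big)^2\le C|z|^2\mathcal E(\psi).\tag{5.4}$$
We repeat Step 1 with family (B), at finitely many of the small scales $\ell_j=(2n^2)^{-j}$ at once. A bump at scale $\ell$ is supported in $\{\ell/n\le d_\Gamma\le n\ell\}$. So bumps at different scales are disjoint.

Each bump contributes at least $c\ell^{d-1-s}-C\ell^{d-1+s}$, in absolute value, to the integral in (5.4). The error comes from outside $B_2$, and is bounded using $\|\nabla u\|_{L^2(B_{n\ell}(y))}\le C\ell^{d/2+s-1}$.

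Select one vector $z_i$ and one sign that account for a fixed fraction of $S=\sum_j\mathcal N_\varepsilon(\ell_j)\ell_j^{d-2}$. Add the corresponding bumps with weights $\ell_j^{s-1}$. Then (5.4) reads $S^2\le CS$.

Hence the full series converges, and $\mathcal N_\varepsilon(\ell_j)\ell_j^{d-2}\to0$ for every $\varepsilon$. This gives $\mathcal H^{d-2}(\Sigma\cap B_1)=0$, and we conclude by scaling. ∎

*Proof of Theorem 1.1.* The $C^s$ bound is Proposition 3.1. The statement on regular points follows from Theorem 1.2, applied to $u_{z,r}$. Indeed, $u_{z,r}\le C|x|^s$ for $z\in\Gamma\cap B_{3/2}$.

Fix a small $\varepsilon>0$. Fix also $m\le d-1$ such that $\mathcal H^m(\Sigma)=0$ for all minimizers in $\mathcal M$.

*Claim.* There is $n$, independent of $u$, such that for $z\in\Gamma\cap B_{3/2}$ and $r\le1/n$, the set $\Gamma\cap\overline B_r(z)$ is covered by two families of balls centered on it:

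1. at most $n$ balls $B_{\rho/4}(y)$, with $\rho\le r$, such that $\Gamma$ is $\varepsilon$-flat in $B_\rho(y)$;
2. finitely many balls of radii $r_i\le r/2$, with $\sum r_i^m\le r^m/2$.

If not, rescaled counterexamples converge to some $v\in\mathcal M$. The free boundary points of $v$ that are regular are centers of $(\varepsilon/10)$-flat balls $B_{2\rho}(y)$ with $\rho\le1$. Its singular points can be covered by small open balls with $\sum(4r_i)^m\le1/2$.

From the balls $B_{\rho/8}(y)$ and the latter balls, extract a finite cover of the free boundary of $v$ in $\overline B_1$. By Lemma 3.2, doubling the radii and moving the centers slightly gives admissible covers along the sequence. This proves the claim.

Now apply the claim again in the balls of the second family, and repeat. In the $j$-th generation, $\sum r_i^m\le2^{-j}r^m$. So $\mathcal H^m$-almost every point of $\Gamma\cap B_1$ lies in a ball of the first kind. In such a ball, $\Omega$ is a $C\varepsilon^\kappa$-Lipschitz epigraph.

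Taking $m=d-1$ and summing over the generations gives $\mathcal H^{d-1}(\Gamma\cap B_1)\le C$. For general $m$, letting $\varepsilon\to0$ along a sequence gives $\mathcal H^m(\Sigma\cap B_1)=0$. We conclude by Proposition 5.3. The same argument shows that
$$\mathcal H^{d-2}(\Sigma\cap B_1)=0\qquad\text{if }s>1/2.\tag{5.5}$$
∎

## 6. Improvement of flatness for $s>1/2$

Throughout this section, $s>1/2$, $0<\alpha<2s-1$, and $\omega(x)=\langle x\rangle^{1+\alpha}$.

We use the following results from [GR, Theorem 1.1, Propositions 3.2 and 6.1]. For each $\nu\in S^{d-1}$ there is a function $b_\nu\asymp t_+^s$ such that $b_\nu(x\cdot\nu)$ is harmonic in $\{x\cdot\nu>0\}$. It belongs to $C^{3s}_{\rm loc}(\mathbb R_+)$, and it is nondecreasing by construction. Up to a factor, $b_\nu(x\cdot\nu)$ is the only continuous function in $L^\infty_\vartheta$, $\vartheta<2s$, that is harmonic in this half-space and vanishes outside it.

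We write $b=b_{e_d}$. Then
$$b'(t)\asymp t^{s-1}\ \text{ for }t>0,\qquad\int_Ib'(t+a)\,b'(t+a')\,dt\le C|I|^{2s-1}\tag{6.1}$$
for all intervals $I$ and all $a,a'$. Indeed, (2.3) gives the upper bound and the Hölder continuity of $b'$. By the mean value theorem, $b'\ge c$ somewhere in $(1,C)$. Lemma 2.2 then gives $b'(1)\ge c$, and we rescale. The integral bound is the Cauchy–Schwarz inequality.

### 6.1. The calibration

Let $K_\delta$ be the restriction of $K$ to $\{\delta<|h|<1/\delta\}$, and let $L_\delta$ be its operator. Define
$$\Pi_\delta(t)=\int\int_{t-|h_d|}^t\big(b(\tau+|h_d|)-b(t)\big)b'(\tau)\,d\tau\,K_\delta(dh).$$
Then $\Pi_\delta=0$ for $t\le0$, and differentiation gives $\Pi_\delta'=-2b'L_\delta b$. As $\delta\to0$, the functions $\Pi_\delta$ increase. Their limit is constant on $\mathbb R_+$, since $Lb=0$ there. This constant is comparable to $1$, by (1.1) and (6.1).

We normalize $b$, and likewise each $b_\nu$, so that the constant equals $1$. The normalization is preserved under rescaling and, by uniqueness, under limits of operators. We put $U_\nu=b_\nu(x\cdot\nu)$ and $U=U_{e_d}$.

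For $\varepsilon\in\mathbb R$ and $\phi:\mathbb R^d\to\mathbb R$, let
$$T[\phi](x)=\int_0^{\phi(x)}b'(x_d+\varepsilon p)\,dp,\qquad\text{so that}\qquad b(x_d+\varepsilon\phi)=U+\varepsilon T[\phi].$$
We identify two functions if they have the same $T[\phi]$. Accordingly, $\phi\le\psi$ means $T[\phi]\le T[\psi]$, which says that the inequality holds for suitable representatives.

Writing $y=x+h$, we define a measure and a set in the variables $(x,h,p,q)$:
$$d\mathfrak m=b'(x_d+\varepsilon p)\,b'(y_d+\varepsilon q)\,dp\,dq\,K(dh)\,dx,\qquad E(\phi)=\{\phi(y)<q<p<\phi(x)\}.$$

**Lemma 6.1.** *Let $\varepsilon\ne0$, and let $\phi,\tilde\phi$ be locally bounded and equal outside a compact subset of $D$. Put $u=b(x_d+\varepsilon\phi)$ and $\tilde u=b(x_d+\varepsilon\tilde\phi)$. Assume $u\in H^s_{\rm loc}(D)\cap L^\infty_\vartheta$. Then*
$$J(\tilde u)-J(u)=2\varepsilon^2\big[\mathfrak m\big(E(\tilde\phi)\setminus E(\phi)\big)-\mathfrak m\big(E(\phi)\setminus E(\tilde\phi)\big)\big],$$
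*provided one of the two measures is finite. The left-hand side is $+\infty$ if $\tilde u-u\notin H^s$.*

*Proof.* By changing variables we may take $\varepsilon=1$. Fix $x,y$, and let $A=b(x_d+\cdot)$ and $B=b(y_d+\cdot)$. Let $S(p_0,q_0)$ be the integral of $A'(p)B'(q)$ over $\{q_0<q<p<p_0\}\cup\{p_0<p<q<q_0\}$. Comparing partial derivatives, we see that
$$\tfrac12\big(A(p_0)-B(q_0)\big)^2=S(p_0,q_0)+\int_{-\infty}^{p_0}(A-B)A'+\int_{-\infty}^{q_0}(B-A)B'.$$
Use this for $\tilde\phi$ and for $\phi$, subtract, and integrate against $K_\delta(dh)\,dx$. The last two terms contribute
$$-\int\big[\Pi_\delta(x_d+\tilde\phi)-\Pi_\delta(x_d+\phi)\big]dx.$$
Now let $\delta\to0$. ∎

Since $E(0)$ is empty, $U$ is a minimizer; unbounded competitors are handled by truncation. So is every $U_\nu$.

**Definition 6.2.** For $\varepsilon\ne0$, we call $\phi$ an *$\varepsilon$-solution* in $D$ if $b(x_d+\varepsilon\phi)$ is a minimizer in $D$.

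Let $Q$ be the form (1.2), and let $\mathcal D=\{\eta\in C_c(\mathbb R^d):Q(\eta)<\infty\}$. A *$0$-solution* is a continuous function $\phi$ on $\mathbb R^d$, with $|\phi|\le C\omega$ and locally finite $Q$-energy, such that $b'\phi$ is harmonic in $\{x_d>0\}$ and $Q(\phi,\eta)=0$ for all $\eta\in\mathcal D$.

If $\phi$ is an $\varepsilon$-solution, $z_d=0$, $r>0$ and $c\ne0$, then
$$c^{-1}\big(\phi(z+rx-\varepsilon ae_d)-a\big)\tag{6.2}$$
is a $(c\varepsilon/r)$-solution for the rescaled operator. We record three estimates.

*Energy inequality.* Let $\phi$ be an $\varepsilon$-solution in $D$, and let $|\nabla\psi|\le A\langle x\rangle^\alpha$. Assume that $S=\{T[\phi]>T[\psi]\}\Subset D\cap B_A$, that $\phi-\psi\le A$ on $S$, and that $|\varepsilon|\le c(A)$. Let $S'$ be the projection of $S$ to $\mathbb R^{d-1}$. Then
$$\mathfrak m\big(E(\phi)\cap\{p>\psi(x)\}\big)\le\mathfrak m\big(E(\phi\wedge\psi)\setminus E(\phi)\big)\le C(A)\,|S'|.\tag{6.3}$$
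To see the second inequality, note that on the middle set, up to a null set, we have $y\in S$ and
$$0<p-\psi(y)<n(h),\qquad0<q-\psi(y)<\min\{n(h),A\},$$
where $n(h)=C(|h|+|h|^{1+\alpha})$. For fixed $y'$, integrate first in $t=y_d+\varepsilon\psi(y)$, using (6.1). What remains is $C|S'|\int n\min\{n,A\}\,dK$. This integral is finite because $1+\alpha<2s$.

The first inequality is Lemma 6.1 for the competitor $\phi\wedge\psi$. For $\varepsilon=0$ it follows from the equation. The computation above also shows that compactly supported Lipschitz functions belong to $\mathcal D$.

*Tails.* Let $H=T[a+A\omega]-T[a-A\omega]$, with $a\in\mathbb R$ and $A>0$. For $x\in B_8$ and $r>0$,
$$\int_{|h|>r}H(x+h)K(dh)\le F(x_d),\qquad\|F\|_{L^1(-8,8)}\le CA\int_{|h|>r}\omega\,dK<\infty.\tag{6.4}$$
Indeed, one can take $F(t)=\int_{|h|>r}\int_{|p-a|\le CA\omega(h)}b'(t+h_d+\varepsilon p)\,dp\,K(dh)$.

*Interior regularity.* Let $\phi$ be an $\varepsilon$-solution in $B_2$, with $|\phi|\le A\omega$ and $|\varepsilon|\le c(A)$. Then $T[\phi]$ is harmonic in $B_{1/2}(e_d)$. We apply Lemma 2.4(b) to $T[\phi]\mathbf 1_{B_{1/2}(e_d)}$, use (6.4), and optimize in $t$. For some $\gamma>0$, this gives
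$$\|\phi\|_{C^\gamma(B_{1/4}(e_d))}\le C(A).\tag{6.5}$$

### 6.2. Hölder estimate

The next lemma is a maximum principle in narrow strips. It takes the place of a barrier.

**Lemma 6.3.** *There is $\rho>0$ such that the following holds for all small $|\varepsilon|\ge0$. Let $\phi$ be an $\varepsilon$-solution in $B_4$ with $\phi\le2\omega$ and $b(x_d+\varepsilon\phi)\le b(4\omega)$ in $\mathbb R^d$. If $\phi\le0$ in $B_2\cap\{x_d\ge\rho\}$, then $\phi\le1/2$ in $B_{1/2}$.*

*Proof.* Let $C_0$ be a large constant, and let $C_0|\varepsilon|\le\rho$. For $k\in[0,1/2]$, put
$$\zeta(x)=2\big(4\max\{|x'|,|x_d|\}-2\big)_+^{1+\alpha},\qquad S_k=\{T[\phi]>T[k+\zeta]\}.$$
The set $S_k$ is open and contained in $B_2\cap\{-8|\varepsilon|<x_d<\rho\}$. Near this strip, $\zeta$ depends only on $x'$.

*Step 1.* Let $x_0\in S_0$, $\ell=\max\{x_{0,d},C_0|\varepsilon|\}$, $a\ge0$ and $\delta\in(0,1/2)$. Suppose that $\phi\le a+\delta$ fails at $x_0$, while $\phi\le a$ in $B_{\delta\ell}((x_0',2\ell))$. We claim that
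$$\mathfrak m\big(E(\phi)\cap\{x\in Z,\ p>a\}\big)\ge c\delta^N\ell^{d-2},\qquad Z=\{|x'-x_0'|<\delta\ell,\ |x_d|<3\ell\}.\tag{6.6}$$

Rescale so that $\ell=1$ and $x_0'=0$. Then $\phi\le18\omega$ and $a\le8$. We first find a point $x_1\in\overline B_{\delta/2}(x_0)$, a radius $r\in[c\delta^N,\delta/8]$, and levels $a\le a_1<a_2\le C$, with two properties:

1. $x_d+\varepsilon p>0$ whenever $x_d>x_{1,d}-2r$ and $p\in[a_1,a_2]$;
2. the function $g=\min\{(\phi-a_1)_+,a_2-a_1\}$ satisfies $\int_{B_r(x_1)}g\ge c\delta^N$.

Suppose first that $x_{0,d}=1$. Take $x_1=x_0$, $r=\delta/8$, and $[a_1,a_2]=[a,a+\delta]$. The function $T[\phi]-T[a]$ is subharmonic in $B_{1/2}(e_d)$, and it is at least $c\delta$ at $x_0$. Lemma 2.4(b) and (6.4), with $t$ a large power of $\delta$, give property 2.

Otherwise $|\varepsilon|=1/C_0$. Let $u=b(x_d+\varepsilon\phi)$. By Proposition 3.1 and (6.1), the function $b^{-1}(u)=(x_d+\varepsilon\phi)_+$ is bounded in $C^s$ near $x_0$. We take $r=c\delta^{1/s}$ and distinguish two cases.

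If $\varepsilon<0$, then $b^{-1}(u)<x_d+\varepsilon(a+\delta/2)$ in $B_{2r}(x_0)$. We take $x_1=x_0$ and $[a_1,a_2]=[a,a+\delta/2]$.

If $\varepsilon>0$, then $u(x_0)>0$. Let $x_1$ maximize $u$ in $\overline B_{\varepsilon\delta/2}(x_0)$. Then $\phi(x_1)\ge a+\delta/2$, and nondegeneracy gives $b^{-1}(u(x_1))\ge c\delta$. We take $a_1=\phi(x_1)-2c'\delta$ and $a_2=\phi(x_1)-c'\delta$, with $c'$ small.

In both cases, $g=a_2-a_1$ in $B_r(x_1)$. So properties 1 and 2 always hold.

Now mollify $g$ with a kernel that is supported in $B_{3r/2}$ and is at least $cr^{-d}$ in $B_r$. The result $\bar g$ is at least $c\delta^N$ at $x_1$, and it vanishes at $(x_1',2)$. So $|\nabla\bar g(x_2)|\ge m:=c\delta^N$ at some point $x_2$ between these two. Also $|D^2\bar g|\le Cr^{-2}$. With $r_1=cmr^2$, Taylor's formula and (1.1) give
$$\int_{B_{r_1}}\big(\bar g(x_2+h)-\bar g(x_2)\big)^2K(dh)\ge cm^2r_1^{2-2s}.$$
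By Jensen's inequality, the integral of $(g(x)-g(y))^2K(dh)\,dx$ over $x,y\in B_{2r}(x_2)$ is at least $c\delta^N$. By property 1 and (6.1), the weights in $\mathfrak m$ are bounded below there for $p,q\in[a_1,a_2]$. This proves (6.6).

*Step 2.* Let $x_0\in S_{k+\delta}$, and put $k_0=k+\delta$. We construct points $x_j\in S_{k_j}$ of increasing height. Given $x_j$, with associated length $\ell_j$, put
$$\delta_j=c\delta\ell_j^{1/(2N)},\qquad a=k_j+\zeta(x_j)-\delta_j,\qquad k_{j+1}=k_j-2\delta_j,$$
where $N$ is the exponent in (6.6). If $\rho$ is small, then $a\ge k_{j+1}+\zeta$ in the corresponding cylinder $Z$.

If $\phi\le a$ in $B_{\delta_j\ell_j}((x_j',2\ell_j))$, we stop. Otherwise we choose $x_{j+1}\in S_{k_{j+1}}$ in this ball. Then $\ell_{j+1}\ge\frac32\ell_j$, so $k_j\ge k$ throughout if $c$ is small. Since $S_k\subset\{x_d<\rho\}$, the construction stops at some $\ell\le\rho$. By (6.6),
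$$\mathfrak m\big(E(\phi)\cap\{p>k+\zeta(x),\ |x'-x_0'|<C\ell\}\big)\ge c\delta^N\ell^{d-3/2}.$$

*Step 3.* Apply Vitali's covering lemma to the resulting cover of $S'_{k+\delta}$. By (6.3), the disjoint balls satisfy $\sum\ell_i^{d-3/2}\le C\delta^{-N}|S_k'|$. With $1+\theta=(d-\frac54)/(d-\frac32)$, we obtain
$$|S'_{k+\delta}|\le C\sum\ell_i^{d-1}\le C\rho^{1/4}\big(\delta^{-N}|S_k'|\big)^{1+\theta}.$$
Since $|S_0'|\le C$, iteration gives $|S'_{1/2}|=0$ when $\rho$ is small. As $S_{1/2}$ is open, it is empty. ∎

**Lemma 6.4.** *There are $\gamma,C>0$ with the following property. Let $\phi$ be an $\varepsilon$-solution in $B_4$, with $|\phi|\le\omega$ and $|\varepsilon|$ small. Then $\chi(x)=\phi(x',\max\{|x_d|,C|\varepsilon|\})$ satisfies $\|\chi\|_{C^\gamma(B_1)}\le C$, and $|\phi-\chi|\le C|\varepsilon|^\gamma$ in $B_1$.*

*Proof. Step 1.* Let $\phi$ be an $\varepsilon$-solution in $B_8$ with $|\phi|\le1+\sigma\omega$. We show that, for small $\sigma$ and $|\varepsilon|$, either $\phi\le1-c$ or $\phi\ge-1+c$ in $B_{1/4}$.

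Changing the signs of $\phi$ and $\varepsilon$, we may assume $\phi(e_d)\le0$. We claim that $\phi\le1-c$ in $B_3\cap\{x_d\ge\rho/2\}$. If not, let $\sigma,\varepsilon,c\to0$. By (6.5), the harmonic functions $T[1]-T[\phi]$ converge locally uniformly in $B_7\cap\{x_d>0\}$, along a subsequence. The limit is nonnegative, is positive at $e_d$, and has a zero. By (6.4), its restriction to any compactly contained domain, extended by zero, is superharmonic there. This contradicts the strong maximum principle.

If $\sigma\le c/2$, Lemma 6.3 applies to (6.2) with $z=0$, $r=1$ and $a=1-c$. It gives $\phi\le1-c/2$ in $B_{1/4}$.

*Step 2.* Now let $\phi$ be as in the lemma, and let $z\in B_2$ with $z_d=0$. Put $r_j=8^{-j}r_0$ and $M_j=9\cdot8^{-j\gamma}$. We construct nested intervals $[a_j-M_j,a_j+M_j]$, with $a_0=0$, that contain the values of $\phi$ in $B_{r_j}(z)$.

Given the intervals up to index $j$, the function (6.2) with parameters $(r_j,a_j,M_j)$ is bounded in absolute value by
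$$2(16\langle x\rangle)^\gamma-1+Cr_0\,\omega.$$
This is at most $1+\sigma\omega$ if $\gamma$ and $r_0$ are small. So Step 1 gives the next interval, as long as $r_j\ge C|\varepsilon|$. Combining this decay with (6.5), at heights $x_d\ge C|\varepsilon|$, proves the lemma. ∎

### 6.3. The linearized problem

We now identify and classify the limits of $\varepsilon$-solutions.

**Lemma 6.5.** *Let $\phi_k$ be $\varepsilon_k$-solutions in $B_{R_k}$ for operators $L_k\to L$. Assume $\varepsilon_k\to0$, $R_k\to\infty$ and $|\phi_k|\le A\omega$. Along a subsequence, suitable representatives converge locally uniformly to a $0$-solution for $L$.*

*Proof.* Lemma 6.4 gives a continuous limit $\chi$, even in $x_d$. By (6.4), $b'\chi$ is harmonic in $\{x_d>0\}$.

*Step 1.* Let $\psi$ satisfy $|\nabla\psi|\le C\langle x\rangle^\alpha$, with $\psi\ge A\omega$ near infinity. We pass to the limit in (6.3). On $\{x_d,y_d>\tau,\ \tau<|h|<1/\tau\}$, the weights converge locally uniformly. Outside this region, the middle term of (6.3) is uniformly small as $\tau\to0$. This follows from the proof of (6.3), since $\int_0^{2\tau}(b')^2\le C\tau^{2s-1}$.

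Thus (6.3) holds for $\chi$, with $\varepsilon=0$. Taking $\psi$ very negative in a ball shows that $\chi$ has locally finite energy. In general, (6.3) says that
$$2Q(\chi,\eta)+Q(\eta)\ge0\qquad\text{for }\eta=\min\{\psi-\chi,0\}.\tag{6.7}$$

*Step 2.* Every $\eta\in\mathcal D$ can be approximated, uniformly on $\{x_d\ge0\}$ and in $Q$, by Lipschitz functions with a common compact support.

Indeed, $Q$ is invariant under translations in $x'$, so we may mollify in $x'$. After subtracting a smooth function, we may then assume $\eta(x',0)=0$. By dominated convergence, $(\eta-\tau)_+-(\eta+\tau)_-\to\eta$ in $Q$ as $\tau\to0$. These functions are supported away from $\{x_d=0\}$, where $b'$ is locally bounded above and below. Their restrictions to the half-space therefore lie in $H^s$, and we mollify them.

*Step 3.* Let $\eta\in\mathcal D$ with $\eta\le0$, and let $\xi$ be a cutoff equal to $1$ on its support. We may take all functions even in $x_d$. Approximate $\xi\chi+\eta$ by Lipschitz functions $g_n$ as in Step 2, with uniform error at most $1/n$. Use (6.7) with
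$$\psi_n=g_n+2/n+(1-\xi)A\omega.$$
Then $\eta_n=\min\{\psi_n-\chi,0\}=\min\{g_n-\xi\chi+2/n,0\}$. These functions are supported in $\operatorname{supp}\eta$ and converge uniformly to $\eta$. Moreover, $\limsup Q(\eta_n)\le Q(\eta)$. So (6.7) holds for $\eta$.

Replacing $\eta$ by $t\eta$ gives $Q(\chi,\eta)\ge0$. The same argument for $-\phi_k$ gives equality. We conclude by splitting a general $\eta$ into its positive and negative parts. ∎

**Lemma 6.6.** *Every $0$-solution has the form $a\cdot x'+c(x_d)$, with $a\in\mathbb R^{d-1}$. If $a=0$, it is constant.*

*Proof.* First let $\chi=\chi(x_d)$, with $\chi(0)=0$. The function $L(b'\chi\mathbf 1_{(0,2)})$ is bounded in $(0,1)$. By (2.1), $L(b\mathbf 1_{(0,2)})\ge c$ there. So for large $C$ and every $\tau>0$, the functions
$$(\pm b'\chi-Cb)\mathbf 1_{(0,2)}-\tau b'$$
are subharmonic in $(0,1)$. They are nonpositive near $0$ and outside $(0,1/2)$. Hence $|b'\chi|\le Cb$ in $(0,1)$.

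Thus $b'\chi$ is continuous, with growth exponent $s+\alpha<2s$. The Liouville theorem of [GR] gives $\chi=cb/b'$. If $c\ne0$, then $1-Ab/b'$ is a $0$-solution for every $A$. For large $A$ it satisfies the assumptions of Lemma 6.3, and yet it equals $1$ at the origin. So $c=0$.

Now let $\chi$ be general. If $|\chi|\le C\langle x\rangle^\beta$ with $0\le\beta\le1+\alpha$, then Lemma 6.4 gives $[\chi]_{C^\gamma(B_R)}\le CR^{\beta-\gamma}$ for $R\ge1$. So each finite difference in $x'$ lowers the growth exponent by $\gamma$, and bounded $0$-solutions are constant. Hence $\chi$ is a polynomial in $x'$.

By its growth, $\chi=a(x_d)\cdot x'+c(x_d)$. The components of $a$ are differences of translates of $\chi$. They are therefore constant, by the first part. ∎

### 6.4. Conclusion

The profiles $b_\nu$ depend on the direction. Before iterating, we need to control this dependence.

**Lemma 6.7.** *(a) We have $|b_\nu^{-1}(b_{\nu'}(t))-t|\le C|\nu-\nu'|\,t$ for all $t>0$.*

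*(b) If $cU$ is a minimizer in $\mathbb R^d$ and $c>0$, then $c=1$.*

*Proof.* (a) The number $\varepsilon=\sup_{t>0}|b_\nu^{-1}(b_{\nu'}(t))/t-1|$ is bounded by a constant. Suppose that $|\nu_k-\nu_k'|/\varepsilon_k\to0$ for some sequence of operators and directions. Rotate and rescale so that $\nu_k=e_d$ and at least half of the supremum is attained at $t=1$. Both profiles have the same limit along a subsequence, so $\varepsilon_k\to0$.

We can write $U_{\nu_k'}=b(x_d+\varepsilon_k\phi_k)$ with $|\phi_k|\le2|x|$. For $z\perp\nu_k'$, we have $\phi_k(\cdot+z)-\phi_k=-z_d/\varepsilon_k=o(|z|)$. So the limit $\chi$ of Lemma 6.5 depends only on $x_d$. But $\chi(0)=0$ and $|\chi(e_d)|\ge1/2$. This contradicts Lemma 6.6.

(b) Let $0\ge\eta\in C_c^\infty(\mathbb R^d)$ with $\eta(0)<0$, and put $u_\varepsilon=b(x_d+\varepsilon\eta)$. By Lemma 6.1 and (6.3), $J(u_\varepsilon)-J(U)=O(\varepsilon^2)$. Hence
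$$J(cu_\varepsilon)-J(cU)=(1-c^2)\,\varepsilon\int\eta(x',0)\,dx'+O(\varepsilon^2).$$
This is nonnegative for both signs of $\varepsilon$ only if $c=1$. ∎

*Proof of Theorem 1.3.* For a minimizer $u$ with $0\in\Gamma$, let $f_u(r)$ be the least $a\ge0$ such that, for some $\nu$,
$$b_\nu(x\cdot\nu-a)\le u(x)\le b_\nu(x\cdot\nu+a)\qquad\text{in }B_r.$$

*Step 1.* We claim that there is $\varepsilon_1>0$ with the following property. If $u$ is a minimizer in $B_{1/\varepsilon_1}$ and $0<\varepsilon\le\varepsilon_1$, then
$$f_u(2^j)\le\varepsilon2^{j(1+\alpha)}\ \text{ for all }j\ge0\quad\Longrightarrow\quad f_u(1/2)\le\varepsilon2^{-1-\alpha}.\tag{6.8}$$

Let $\nu_j$ be optimal for $f_u(2^j)$, and rotate so that $\nu_0=e_d$. Comparing positivity sets gives $|\nu_{j+1}-\nu_j|\le C\varepsilon2^{j\alpha}$. Hence $|\nu_j-e_d|\le C\varepsilon2^{j\alpha}$. By Lemma 6.7(a), $u=b(x_d+\varepsilon\phi)$ with $|\phi|\le C\omega$.

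Suppose that (6.8) fails along a sequence with $\varepsilon_1\to0$. By Lemmas 6.5 and 6.6, $\phi_k\to\chi=a\cdot x'+c(x_d)$. Since $0\in\Gamma_k$, we have $\chi(0)=0$.

Let $n_k$ be the unit vector in the direction $(\varepsilon_ka,1)$. By Lemma 6.7(a), $U_{n_k}=b(x_d+\varepsilon_k\tilde\phi_k)$ with $|\tilde\phi_k|\le C|x|$. As in the proof of that lemma, $\tilde\phi_k$ converges to a $0$-solution with tangential gradient $a$. It vanishes at the origin, so it equals $\chi$ by Lemma 6.6.

Thus, in $B_1$, $u_k$ lies between the translates $U_{n_k}(\cdot\pm o(\varepsilon_k)e_d)$. This is a contradiction.

*Step 2.* Let $u$ be as in Theorem 1.2, let $z\in\Gamma\cap B_{1/2}$, and put $r=\sqrt{\varepsilon_0}$. As $\varepsilon_0\to0$, every limit of the functions $v=u_{z,r}$ is a nonzero minimizer. It is harmonic in $\{x_d>0\}$ and vanishes outside. By [GR, Proposition 6.1] and Lemma 6.7(b), it equals $U$.

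By Lemma 3.2, $f_v(R)\to0$ for each fixed $R$. Also $f_v(R)\le CR$ for all $R$, because $v\le C|x|^s$. So for small $\varepsilon_0$, the function $v$ satisfies the assumption of (6.8) with $\varepsilon=\varepsilon_1$. Then $v_{0,1/2}$ satisfies it with $2^{-\alpha}\varepsilon_1$, and we iterate.

We obtain $f_v(\rho)\le C\rho^{1+\alpha}$ for $\rho\le1$, and the optimal directions converge at the rate $\rho^\alpha$. So the Lipschitz function $g$ of Theorem 1.2 is pointwise $C^{1,\alpha}$ at every point, with a uniform constant. This gives $\|g\|_{C^{1,\alpha}}\le C$.

In particular, $\Gamma$ is a $C^{1,\alpha}$ hypersurface near each regular point, and $\Sigma$ is relatively closed. Together with (5.5), this completes the proof. ∎
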